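\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mf}{\mathcal M}
\newcommand{\Nf}{\mathcal N}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ul}{\mathrm{ul}}

\title{{\sc Steady breathers for Ricci flow}}
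\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n\ge6$ we construct a complete Ricci flow of bounded
curvature that is periodic modulo diffeomorphisms but is not a Ricci soliton,
and a complete steady Ricci soliton of bounded curvature that is not a
gradient soliton.
\end{abstract}

\section{Introduction}

A solution $g(t)$ of the Ricci flow equation
\begin{equation}\label{eq:rf}
  \frac{\partial}{\partial t}g(t)=-2\Ric[g(t)]
\end{equation}
is a \emph{breather} if $g(t_2)=\alpha\,\phi^*g(t_1)$ for some times $t_1<t_2$,
some diffeomorphism $\phi$ and some $\alpha>0$. It is shrinking, steady or
expanding according as $\alpha<1$, $\alpha=1$ or $\alpha>1$. The steady
breathers are thus the periodic orbits of the flow on the space of metrics
modulo diffeomorphisms. The fixed points are the steady Ricci solitons. Here a
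metric is a \emph{Ricci soliton} if $\Ric=\frac12\Lie_Yg+\mu g$ for some vector
field $Y$ and some $\mu\in\R$. It is steady if $\mu=0$, and it is a
\emph{gradient} soliton if $Y$ can be chosen to be a gradient.

One of the first uses that Perelman made of his monotone functionals was the
following, of which the steady and expanding cases were known earlier (see
Ivey \cite{Ive93}).

\begin{thm}{\rm(Perelman \cite{Per02}.)}\label{thm:perelman}
  Every breather on a closed manifold is a gradient Ricci soliton.
\end{thm}

This makes two assertions: breathers are solitons, and solitons are gradient.
For complete noncompact manifolds, both survive in the shrinking case. Naber
\cite{Nab10} proved that shrinking solitons of bounded curvature are gradient.
Following work of Lu--Zheng \cite{LZ18} and Y.~Zhang \cite{Zha19},
Cheng--Zhang \cite{ChZ21} proved that a complete shrinking breather with Ricci
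curvature bounded below is a gradient soliton. In the expanding case both
assertions fail. Non-gradient expanding solitons appear in the work of Lauret
\cite{Lau01} and Baird--Danielo \cite{BD07}, and Topping \cite{Top21}
constructed expanding breathers that are not solitons.

In the steady case there are rigidity theorems under additional hypotheses,
such as asymptotic flatness \cite{OSW05} or positivity of the curvature
operator. For instance, Hamilton \cite{Ham93} showed that a complete, simply
connected eternal solution with bounded, positive curvature operator is a
steady gradient soliton if its scalar curvature attains a maximum in
space-time. To the best of our knowledge, no counterexample to either
assertion is known in this case, which leaves the question:
\begin{quote}
  {\em Must a complete steady breather of bounded curvature be a soliton, and
  must a complete steady soliton of bounded curvature be gradient?}
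\end{quote}
We show that both answers are negative.

\begin{thm}{\rm\bf(Main theorem.)}\label{thm:main}
  Let $n\ge6$. On $\R^{n-2}\times S^2$ there exist
  \begin{enumerate}
  \item[\rm(i)] a complete Ricci flow $\bigl(g(t)\bigr)_{t\in\R}$ of uniformly
    bounded curvature, a diffeomorphism $\phi$ and a number $P>0$ such that
    $g(t+P)=\phi^*g(t)$ for all $t\in\R$, but no $g(t)$ is a Ricci soliton;
  \item[\rm(ii)] a complete metric $g$ of bounded curvature such that
    $\Ric=\frac12\Lie_Yg$ for some vector field $Y$, but $\Ric\ne\nabla^2f$
    for every function $f$.
  \end{enumerate}
\end{thm}

\begin{rmk}
  One can always spoil the vector field of a gradient soliton by adding a
  Killing field to it. Part (ii) says more, namely that no choice of $Y$ is a
  gradient. Since the manifold is simply connected, passing to a cover does
  not help either. Our method says nothing in dimensions below six.
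\end{rmk}

The idea comes from the construction by Giesen and Topping \cite{GT13} of Ricci
flows whose curvature is unbounded at all times. Under Ricci flow, the tip of
Hamilton's cigar consumes the cylindrical end at constant speed, so that
distance along a cigar is converted into delay in time. Giesen and Topping
plant longer and longer cigars in order to dictate what happens at later and
later times. We use a single cigar and plant an oscillating pattern along its
end, which the tip will then meet periodically.

Left alone, such a pattern diffuses away long before the tip arrives. We
therefore take the product of the cigar with a Ricci-flat manifold that is
\emph{unstable}, namely the Riemannian Schwarzschild manifold, and write the
pattern in the unstable direction. Far down the cigar the pattern is
exponentially small. It grows exponentially while it waits, and it always
reaches the tip with the same size. A rotationally symmetric pattern gives the
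breather. A spiral pattern gives a flow that rotates rigidly as seen from the
tip, and this is the non-gradient soliton. The main technical difficulty is
that the pattern displaces the tip by an amount that varies over the second
factor and decays only slowly. We absorb this by using shifted cigars, which
serve as barriers in \cite{GT13}, as a nonlinear ansatz. The pseudolocality and
isoperimetric arguments of \cite{GT13} are not needed.

Amplification of an incoming signal by an unstable medium is familiar in fluid
mechanics as convective instability \cite{HM90}. The use of exponential weights
to move the spectrum of a travelling wave goes back to Sattinger \cite{Sat76},
and weighted $L^2$ spaces were used for the stability of steady solitons by
Deruelle \cite{Der15}. The instability of the Schwarzschild metric was found by
Gross, Perry and Yaffe \cite{GPY82}, and Takahashi \cite{Tak14} constructed an
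ancient Ricci flow emerging from it.

In \S\ref{ssec:cigar} and \S\ref{ssec:schw} we study the two factors
separately, and in \S\ref{ssec:frame} we write down the flow on their product
as seen from the tip. The heart of the paper is \S\ref{ssec:periodic}, where we
show that the periodic solutions of the linearised equation given by our
patterns can be perturbed to periodic solutions of the full equation. In
Section \ref{sec:proof} we prove Theorem \ref{thm:main} by examining the lowest
eigenvalue of the Ricci tensor of these solutions. Standard analytic facts are
collected in the appendix.

\section{Ricci flows near a product with the cigar}

We write $\Delta=-\nabla^*\nabla$ on all tensors, and
$\Rm(h)_{ij}=R_{iajb}h^{ab}$, with the sign convention $\Rm(g)=\Ric$. Sobolev
spaces $H^k$ are taken with respect to the Riemannian measure, and $H^k_\ul$ is
the uniformly local space defined in the appendix. The notation $a\lesssim b$
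means $a\le Cb$ with $C$ independent of the functions involved. Throughout,
$\omega:=\frac1{10}$.

\subsection{The cigar}\label{ssec:cigar}

Let $\Sigma=\C$, and write $z=\ee^{\ii\theta}\sinh s$. The cigar metric is
\[
  g_\Sigma=\sigma|\dd z|^2=\dd s^2+\tanh^2\!s\,\dd\theta^2,
  \qquad\text{where }\sigma:=\frac1{1+|z|^2}.
\]
Set $c:=\cosh s=\sigma^{-1/2}$ and
$X:=\nabla\log c^2=2|z|\partial_{|z|}=2\tanh s\,\partial_s$. Then
\[
  \Ric=\nabla X=2\sigma g_\Sigma\qquad\text{and}\qquad|X|^2=4(1-\sigma),
\]
and consequently
\begin{equation}\label{eq:conj}
  c\,(\Delta+\nabla_X)\,c^{-1}=\Delta-1-\sigma .
\end{equation}
Dilations of $\C$ preserve $X$ and shift the cigar along itself. Hence for
every constant $p>-1$,
\begin{equation}\label{eq:shifted}
  g_p:=\frac{g_\Sigma}{1+p\sigma}=\frac{|\dd z|^2}{1+p+|z|^2}
  \qquad\text{satisfies}\qquad 2\Ric[g_p]=\Lie_Xg_p .
\end{equation}

\begin{lemma}\label{lem:gap}
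  The operator $\Delta-1+3\sigma$ on $L^2(\Sigma)$ annihilates $c^{-1}$. For
  some $\delta\in(0,\frac18]$, it is at most $-\delta$ on the orthogonal
  complement of $c^{-1}$.
\end{lemma}

\begin{proof}
  One computes $\Delta c^{-1}=(1-3\sigma)c^{-1}$. Since $\sigma\to0$ at
  infinity, the essential spectrum lies in $(-\infty,-1]$. The eigenfunction
  $c^{-1}$ is positive and in $L^2$, so it is the ground state. Its eigenvalue
  is therefore the top of the spectrum, and is simple and isolated.
\end{proof}

The first part of the next lemma provides the patterns. What matters is that
they decay faster than $c^{-1/2}$, so that their squares lie in the space
$c^{-1}L^2$ on which $\Delta+\nabla_X$ is self-adjoint.

\begin{lemma}\label{lem:ode}
  {\rm(a)} For $m\in\{0,1\}$ there is a smooth function
  $U_m=a(s)\ee^{\ii m\theta}$ on $\Sigma$, with $a(s)=s^m(1+O(s^2))$ as
  $s\to0$, such that
  \[
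    (\Delta+X+2)U_m=\ii\omega U_m\qquad\text{and}\qquad c^{1/2}U_m\in H^8 .
  \]
  {\rm(b)} For each real $\mu>\frac78$ there is a linear map $f\mapsto a$
  between rotationally symmetric functions such that $(\Delta+X+\mu)a=f$ and
  $\|c^{1/2}a\|_{H^8}\lesssim\|cf\|_{H^6}$.
\end{lemma}

\begin{proof}
  For $\zeta\in\C$, the operator $\Delta+X+\zeta$ acts on
  $a(s)\ee^{\ii m\theta}$ by
  \begin{equation}\label{eq:ode}
    a\longmapsto a''+2\coth(2s)\,a'+(\zeta-m^2\coth^2\!s)\,a .
  \end{equation}
  For $s\ge1$, the coefficients differ by $O(\ee^{-2s})$ from those of a
  constant coefficient operator with characteristic roots
  $-1\pm\sqrt{1+m^2-\zeta}$. In (a) we have $\zeta=2-\ii\omega$, and in (b) we
  have $m=0$ and $\zeta=\mu$. In each case the real part of the square root has
  modulus less than $\frac25$. By Gronwall's inequality, the propagator of the
  first order system for $(a,a')$ from $s_1\ge1$ to $s_2\ge s_1$ is bounded by
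  $C\ee^{-\frac35(s_2-s_1)}$.

  For (a), take the Frobenius solution at $s=0$ with exponent $m$. Then $a/s^m$
  is an even analytic function near $0$, so $U_m$ is smooth. Moreover
  $|a|\lesssim\ee^{-3s/5}$, so $c^{1/2}U_m\in L^2$. Interior elliptic estimates
  on unit balls give $c^{1/2}U_m\in H^8$.

  For (b), let $a$ solve the Volterra equation
  \[
    a(s)=\int_0^s\frac1{\sinh2s_1}\int_0^{s_1}
    \bigl(f-\mu a\bigr)(s_2)\,\sinh2s_2\,\dd s_2\,\dd s_1 .
  \]
  By Sobolev embedding, $|f|\lesssim\ee^{-s}\|cf\|_{H^6}$. Thus
  $|a|+|a'|\lesssim\|cf\|_{H^6}$ on $[0,1]$, and the propagator bound gives
  $|a|\lesssim\ee^{-3s/5}\|cf\|_{H^6}$ everywhere. We conclude as in (a).
\end{proof}

\subsection{The Schwarzschild metric}\label{ssec:schw}

For $r_0>0$, the Riemannian Schwarzschild metric on $\Nf=\R^2\times S^2$ is
\[
  g_\Nf=V\dd\tau^2+\frac{\dd r^2}V+r^2g_{S^2},\qquad V=1-\frac{r_0}r,
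  \qquad r\ge r_0,\quad\tau\in\R/4\pi r_0\Z .
\]
It is smooth, complete and Ricci-flat, and has bounded geometry. The function
$r$ is smooth, and its covariant derivatives of every positive order are
bounded. The group $G=U(1)\times SO(3)$ acts by isometries, and its orbits are
the level sets of $r$. In the obvious orthonormal frame the curvature operator
is diagonal. The sectional curvature is $r_0/r^3$ for the $(\tau,r)$-plane and
the plane tangent to $S^2$, and $-r_0/(2r^3)$ for the other four coordinate
planes. All covariant derivatives of the curvature are $O(r^{-3})$.

Let $L_\Nf:=\Delta+2\Rm$, acting on $G$-invariant symmetric $2$-tensors in
$L^2(\Nf)$. The following instability is that of \cite{GPY82}. We include a
proof, using a test tensor of the kind that appears in \cite{BO23}.

\begin{lemma}\label{lem:unstable}
  We can choose $r_0$ so that the top of the spectrum of $L_\Nf$ is an
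  eigenvalue equal to $2$. The spectrum above $\frac78$ consists of finitely
  many eigenvalues of finite multiplicity. Each corresponding eigentensor
  $\eta$ is trace-free and divergence-free, and satisfies $r\eta\in H^8$.
\end{lemma}

\begin{proof}
  The curvature tends to zero at infinity, so the essential spectrum lies in
  $(-\infty,0]$. Take $r_0=1$ for the moment, and let
  $J=g_\Nf-2r^2g_{S^2}$. Then
  \[
    |J|^2=4,\qquad|\nabla J|^2=16Vr^{-2},\qquad\Rm(J)=2r^{-3}J .
  \]
  The volume form is a constant multiple of $r^2\dd r$ on invariant functions.
  So for $h=r^{-2}J\in H^1$, the integral
  $\int_\Nf\bigl(2\langle\Rm(h),h\rangle-|\nabla h|^2\bigr)$ is a positive
  multiple of
  \[
    \int_1^\infty\bigl(16r^{-7}-32Vr^{-6}\bigr)r^2\,\dd r
    =\int_1^\infty\bigl(48r^{-5}-32r^{-4}\bigr)\dd r=\frac43>0 .
  \]
  Hence the top of the spectrum is a positive eigenvalue. It scales like
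  $r_0^{-2}$, so we can make it equal to $2$.

  Suppose that $L_\Nf\eta=\mu\eta$ with $\mu>0$. Since $\Nf$ is Ricci-flat, the
  trace and the divergence of $\eta$ are $L^2$ solutions of
  $\Delta\xi=\mu\xi$, so they vanish. Finally $\eta\in H^8$ and
  $(\mu-\Delta)\eta=2\Rm(\eta)\in r^{-1}H^6$, so Lemma \ref{lem:weight} gives
  $r\eta\in H^8$.
\end{proof}

From now on we fix this $r_0$, and a real eigentensor $\eta\not\equiv0$ with
$L_\Nf\eta=2\eta$.

The displacement of the tip will be a function on $\Nf$ in the following space.
Let $\cP$ consist of the real $G$-invariant functions $p\in H^8_{\rm loc}(\Nf)$
that tend to zero at infinity and have
\[
  \|p\|_\cP:=\|r\Delta p\|_{H^6}<\infty .
\]

\begin{lemma}\label{lem:poisson}
  The Laplacian is a bijection from $\cP$ to the real $G$-invariant functions
  in $r^{-1}H^6(\Nf)$. In particular $\cP$ is a Banach space. For
  $p,\tilde p\in\cP$,
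  \begin{equation}\label{eq:pest}
    \|p\|_{H^8_\ul}\lesssim\|p\|_\cP\qquad\text{and}\qquad
    \|r\,\dd p\otimes\dd\tilde p\|_{H^6}\lesssim\|p\|_\cP\|\tilde p\|_\cP .
  \end{equation}
\end{lemma}

\begin{proof}
  Injectivity follows from the maximum principle. Let $\varphi=\varphi(r)$ with
  $\|r\varphi\|_{H^6}=1$. Since
  $\Delta p=r^{-2}\bigl(r(r-r_0)p'\bigr)'$, we set
  \[
    p'(r)=\frac1{r(r-r_0)}\int_{r_0}^r\varphi(\rho)\rho^2\,\dd\rho .
  \]
  We have $|p'|\lesssim r^{-3/2}$. For $r\le2r_0$ this is because $\varphi$ is
  bounded, and for $r\ge2r_0$ it follows from Cauchy--Schwarz and
  $\int\varphi^2\rho^4\,\dd\rho\lesssim1$. So $p'$ has a primitive $p$ that
  tends to zero at infinity, and $p$ is a bounded Lipschitz solution of
  $\Delta p=\varphi$ on $\Nf$.

  For $y\in\Nf$ put $b(y)=\|\varphi\|_{H^6(B_2(y))}$, so that $b\lesssim1$ and
  $\int_\Nf r^2b^2\lesssim1$. Interior elliptic estimates give the first
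  inequality of \eqref{eq:pest}. Applied to $p-p(y)$, they also give
  \[
    e(y):=\|\dd p\|_{H^6(B_1(y))}\lesssim r(y)^{-3/2}+b(y).
  \]
  Therefore $\int_\Nf r^2e^4\lesssim\int_\Nf(r^{-4}+r^2b^2)\lesssim1$. The
  second inequality follows from this, from the algebra property of $H^6$ on
  unit balls, and from Cauchy--Schwarz.
\end{proof}

\subsection{The flow as seen from the tip}\label{ssec:frame}

Let $\Mf=\Sigma\times\Nf\cong\R^4\times S^2$, with the metric
$\bar g=g_\Sigma+g_\Nf$. This is a steady soliton of bounded geometry, with
$\Ric[\bar g]=\nabla X$. Unless stated otherwise, norms, covariant derivatives
and curvature on $\Mf$ refer to $\bar g$.

For a metric $g=\bar g+h$, let
$W^k=g^{ab}\bigl(\Gamma^k_{ab}[g]-\Gamma^k_{ab}[\bar g]\bigr)$ be the DeTurck
vector field. We will look for time-periodic solutions of
\begin{equation}\label{eq:frame}
  \frac{\partial h}{\partial t}=\cE(h):=-2\Ric[g]+\Lie_{X+W}\,g .
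\end{equation}
We have $\Lie_Xh=\nabla_Xh+\Ric\cdot h+h\cdot\Ric$. Combining this with Shi's
formula \eqref{eq:shi} gives
\begin{equation}\label{eq:LQ}
  \cE(h)=Lh+Q(h),\qquad L:=\Delta+\nabla_X+2\Rm .
\end{equation}
On expanding $g^{-1}$ as a geometric series, $Q(h)$ becomes a power series with
positive radius of convergence. Each of its terms is a contraction of
\emph{at least two} factors taken from $h$, $\nabla h$ and $\nabla^2h$,
possibly together with the curvature of $\bar g$.

Now we allow the parameter $p$ in \eqref{eq:shifted} to be a function on $\Nf$,
and define
\[
  \Psi(p):=g_p-g_\Sigma=-\frac{p\sigma}{1+p\sigma}\,g_\Sigma .
\]
The point of the next lemma is that every term contains $\Delta p$ or two
factors of $\dd p$. The function $p$ itself decays too slowly for a term such
as $p^2$ to be admissible.

\begin{lemma}\label{lem:shift}
  For a $C^2$ function $p>-1$ on $\Nf$,
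  \begin{equation}\label{eq:shift}
    \cE(\Psi(p))=-\frac{\sigma\Delta p}{(1+p\sigma)^2}\,g_\Sigma
    +\frac{\sigma^2|\dd p|^2}{(1+p\sigma)^3}\,g_\Sigma
    +\frac{\sigma^2}{(1+p\sigma)^2}\,\dd p\otimes\dd p .
  \end{equation}
\end{lemma}

\begin{proof}
  Write $g=g_p+g_\Nf$, where $g_p=\ee^{2\psi}g_\Sigma$ and
  $\psi=-\frac12\log(1+p\sigma)$. Let $i,j$ be indices on $\Sigma$ and $a,b$
  indices on $\Nf$. The Ricci tensor of such a twisted product is
  \begin{gather*}
    \Ric_{ij}=\Ric[g_p]_{ij}
    -\bigl(\Delta_\Nf\psi+2|\nabla_\Nf\psi|^2\bigr)(g_p)_{ij},\\
    \Ric_{ia}=-\partial_i\partial_a\psi,\qquad
    \Ric_{ab}=-2\bigl(\nabla_a\nabla_b\psi+\partial_a\psi\,\partial_b\psi\bigr),
  \end{gather*}
  where $\Ric[g_p]$ is computed with $p$ frozen. A conformal change in two
  dimensions contributes nothing to the DeTurck field, so
  $W=-2\nabla_\Nf\psi$. The corresponding components of $\Lie_Wg$ are
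  \[
    -4|\nabla_\Nf\psi|^2(g_p)_{ij},\qquad
    -2\partial_i\partial_a\psi,\qquad-4\nabla_a\nabla_b\psi .
  \]
  Finally $\Lie_Xg=2\Ric[g_p]$ by \eqref{eq:shifted}. Adding up,
  \[
    \cE(\Psi(p))=2(\Delta_\Nf\psi)\,g_p+4\,\dd_\Nf\psi\otimes\dd_\Nf\psi,
  \]
  which is \eqref{eq:shift}.
\end{proof}

\subsection{Periodic solutions}\label{ssec:periodic}

All tensors on $\Mf$ are from now on assumed to be $G$-invariant. Fix
$m\in\{0,1\}$, and let $\rho_\alpha$ be the rotation of $\Sigma$ through the
angle $\alpha$. We consider time-dependent real symmetric $2$-tensors with the
symmetry
\begin{equation}\label{eq:sym}
  \rho_\alpha^*h(t)=h\Bigl(t+\frac{m\alpha}\omega\Bigr)
  \qquad\text{for all }\alpha,t\in\R .
\end{equation}
For $m=0$ these are rotationally symmetric, and for $m=1$ they rotate rigidly.

\begin{defn}
  Let $\cX$ and $\cY$ be the Banach spaces of Fourier series
  $h(t)=\sum_{j\in\Z}\ee^{\ii j\omega t}h_j$ with $h_{-j}=\overline{h_j}$ that
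  satisfy \eqref{eq:sym} and for which, respectively,
  \[
    \|h\|_\cX:=\sum_j\|c^{1/2}r\,h_j\|_{H^8}<\infty
    \qquad\text{and}\qquad
    \|h\|_\cY:=\sum_j\|c\,r\,h_j\|_{H^6}<\infty .
  \]
\end{defn}

For either value of $m$, the mean $h_0$ is rotationally symmetric. The
derivatives of $\log c$ and $\log r$ of every positive order are bounded, so
the weights can be moved past derivatives. By Lemmas \ref{lem:ode}(a) and
\ref{lem:unstable}, the tensor
\begin{equation}\label{eq:v}
  v:=u\,\eta,\qquad\text{where }u:=\mathrm{Re}\bigl(\ee^{\ii\omega t}U_m\bigr),
\end{equation}
lies in $\cX$ and satisfies $\partial_tv=Lv$. To perturb it we need a right
inverse for $\partial_t-L$. We can afford to lose half of the exponential
weight, because the nonlinearity is quadratic.

\begin{prop}\label{prop:linear}
  There is a bounded linear map $S:\cY\to\cX\times\cP$ such that
  $(k,p)=Sf$ satisfies
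  \begin{equation}\label{eq:linear}
    (\partial_t-L)k+\sigma(\Delta p)\,g_\Sigma=f .
  \end{equation}
\end{prop}

\begin{proof}
  By \eqref{eq:conj},
  \[
    A:=c\,L\,c^{-1}=\Delta-1-\sigma+2\Rm ,
  \]
  which is self-adjoint on $L^2(\Mf)$. We solve for each Fourier coefficient
  separately.

  \emph{Step 1: nonzero frequencies.} Let $j\ne0$. For real $x$ we have
  $|\ii j\omega-x|\ge\max\{\omega,|x|\}$. By the spectral theorem and
  \eqref{eq:normeq}, the resolvents $(\ii j\omega-A)^{-1}$ are bounded from
  $H^6$ to $H^8$, uniformly in $j$. By Lemma \ref{lem:weight}, they are also
  uniformly bounded from $r^{-1}H^6$ to $r^{-1}H^8$. So
  $k_j:=c^{-1}(\ii j\omega-A)^{-1}(cf_j)$ satisfies $(\ii j\omega-L)k_j=f_j$
  and
  \[
    \|c\,r\,k_j\|_{H^8}\lesssim\|c\,r\,f_j\|_{H^6}.
  \]
  The resolvent commutes with rotations, and $k_{-j}=\overline{k_j}$, so the
  required symmetries hold.

  \emph{Step 2: the spectrum of $A$.} The bundle of symmetric $2$-tensors is
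  the sum of four parallel subbundles, and each is preserved by $\Rm$:
  \[
    \R g_\Sigma\ \oplus\ \mathrm{Sym}^2_0T^*\Sigma\ \oplus\
    (T^*\Sigma\otimes T^*\Nf)\ \oplus\ \mathrm{Sym}^2T^*\Nf .
  \]
  On the first three, $2\Rm$ acts as multiplication by $4\sigma$, $-4\sigma$
  and $0$ respectively. Thus $A\le-1$ on the second and third, while
  \begin{align*}
    A&=(\Delta_\Sigma-1+3\sigma)+\Delta_\Nf&&\text{on the first,}\\
    A&=(\Delta_\Sigma-1-\sigma)+L_\Nf&&\text{on the fourth.}
  \end{align*}
  Let $\eta_1,\dots,\eta_l$ be a real orthonormal family of eigentensors of
  $L_\Nf$ that spans its spectral subspace above $\frac78$, with eigenvalues
  $\mu_1,\dots,\mu_l$. Let $\Pi_0$ be the orthogonal projection onto the tensors
  $c^{-1}\varphi\,g_\Sigma$ with $\varphi\in L^2(\Nf)$. Let $\Pi_1$ be the
  orthogonal projection onto the tensors $\sum_ia_i\eta_i$ with
  $a_i\in L^2(\Sigma)$. Both commute with $A$, and by Lemma \ref{lem:gap},
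  \begin{equation}\label{eq:gap}
    A\le-\delta\qquad\text{on }\ker\Pi_0\cap\ker\Pi_1 .
  \end{equation}
  Both projections are bounded on $r^{-1}H^6$. For $\Pi_0$ this is because it
  commutes with multiplication by $r$, and for $\Pi_1$ it is because
  $r\eta_i\in H^8(\Nf)$.

  \emph{Step 3: frequency zero.} Applying these projections to $cf_0$, we write
  \[
    f_0=\sigma\varphi\,g_\Sigma+\sum_{i=1}^l\xi_i\eta_i+f^\perp,
    \qquad cf^\perp\in\ker\Pi_0\cap\ker\Pi_1 .
  \]
  Here $\varphi$ is an invariant function on $\Nf$, the $\xi_i$ are
  rotationally symmetric functions on $\Sigma$, and
  \[
    \|r\varphi\|_{H^6(\Nf)}+\sum_i\|c\,\xi_i\|_{H^6(\Sigma)}
    +\|c\,r\,f^\perp\|_{H^6}\lesssim\|c\,r\,f_0\|_{H^6}.
  \]
  For the first part, Lemma \ref{lem:poisson} gives $p\in\cP$ with
  $\Delta p=\varphi$. For the second, Lemma \ref{lem:ode}(b) gives $a_i$ with
  $(\Delta_\Sigma+X+\mu_i)a_i=-\xi_i$. Then $-L(a_i\eta_i)=\xi_i\eta_i$, and
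  $\|c^{1/2}r\,a_i\eta_i\|_{H^8}\lesssim\|c\,\xi_i\|_{H^6}$.

  For the third part, \eqref{eq:gap} gives $w\in\ker\Pi_0\cap\ker\Pi_1$ with
  $-Aw=cf^\perp$ and $\|w\|_{H^8}\lesssim\|cf^\perp\|_{H^6}$. It remains to
  recover the weight $r$. Let $\Rm_\Nf$ be the part of $\Rm$ that comes from
  $\Nf$, and put $A_0:=A-2\Rm_\Nf$. By Step 2, $\Pi_0$ commutes with $A_0$ and
  $\Pi_0-A_0\ge\delta$. So $\Pi_0-A_0$ is an isomorphism from $H^8$ to $H^6$,
  and Lemma \ref{lem:weight} applies to it. Since
  \[
    (\Pi_0-A_0)w=cf^\perp+2\Rm_\Nf(w)
  \]
  and $\Rm_\Nf$ is $O(r^{-3})$ along with its derivatives, we obtain
  $\|rw\|_{H^8}\lesssim\|c\,r\,f^\perp\|_{H^6}$.

  Now $k_0:=\sum_ia_i\eta_i+c^{-1}w$ is real and rotationally symmetric, and
  $-Lk_0+\sigma(\Delta p)g_\Sigma=f_0$. Summing over $j$ completes the proof.
\end{proof}

\begin{prop}\label{prop:nonlinear}
  For all sufficiently small $\ep>0$, equation \eqref{eq:frame} has a smooth
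  solution $h_\ep$ on $\Mf\times\R$ that has period $2\pi/\omega$, satisfies
  \eqref{eq:sym}, and obeys
  \begin{equation}\label{eq:expansion}
    \sup_{t\in\R}\|h_\ep(t)-\ep v(t)\|_{C^4(\Mf)}\lesssim\ep^2 .
  \end{equation}
\end{prop}

\begin{proof}
  For small $(k,p)\in\cX\times\cP$, define
  \[
    \cF(k,p):=\Bigl[Q\bigl(\Psi(p)+k\bigr)-Q\bigl(\Psi(p)\bigr)\Bigr]
    +\Bigl[\cE\bigl(\Psi(p)\bigr)+\sigma(\Delta p)\,g_\Sigma\Bigr].
  \]
  We seek a solution of the form $h=\ep v+k+\Psi(p)$. Since $\partial_tv=Lv$
  and $p$ does not depend on time, \eqref{eq:LQ} shows that \eqref{eq:frame} is
  equivalent to
  \begin{equation}\label{eq:reduced}
    (\partial_t-L)k+\sigma(\Delta p)\,g_\Sigma=\cF(\ep v+k,p).
  \end{equation}

  We claim that $\cF$ is an analytic map from a neighbourhood of the origin in
  $\cX\times\cP$ to $\cY$, and that it has no constant or linear term. By
  \eqref{eq:pest}, the map $p\mapsto c^2\Psi(p)$ is analytic with values in
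  $H^8_\ul(\Mf)$ and vanishes at $p=0$. Each monomial in the first bracket has
  the form $\nabla^{i}k*\nabla^{i'}k'*Z$ with $i,i'\le2$. Here $k'$ is $k$ or
  $\Psi(p)$, and $Z$ is a product of further factors of the same kind and
  possibly the curvature of $\bar g$. For time-independent tensors,
  \[
    \bigl\|c\,r\,\nabla^{i}k*\nabla^{i'}k'*Z\bigr\|_{H^6}\lesssim
    \|c^{1/2}r\,k\|_{H^8}\,\|c^{1/2}k'\|_{H^8_\ul}\,\|Z\|_{H^6_\ul},
  \]
  and $H^6_\ul$ is a Banach algebra. The same estimates hold for absolutely
  convergent Fourier series, because $\ell^1(\Z)$ is closed under convolution.
  So the first bracket is a convergent power series in $\cY$ that begins at
  second order.

  By Lemma \ref{lem:shift}, the second bracket equals
  \[
    \sigma\Delta p\,\bigl(1-(1+p\sigma)^{-2}\bigr)g_\Sigma
    +\sigma^2|\dd p|^2(1+p\sigma)^{-3}g_\Sigma
    +\sigma^2(1+p\sigma)^{-2}\,\dd p\otimes\dd p .
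  \]
  As $c\,\sigma\in H^6(\Sigma)$, the estimates \eqref{eq:pest} show that this
  too is a convergent power series in $\cY$ that begins at second order.
  Finally, $\cF$ commutes with $G$, with rotations and with time translations,
  so it preserves the symmetries. This proves the claim.

  By the implicit function theorem, for small $\ep$ the equation
  \[
    (k,p)=S\,\cF(\ep v+k,p)
  \]
  has a solution with $\|k\|_\cX+\|p\|_\cP\lesssim\ep^2$. By Proposition
  \ref{prop:linear}, it solves \eqref{eq:reduced}. The embedding
  $H^8_\ul\subset C^4$ gives \eqref{eq:expansion}. The tensor $h_\ep$ is
  continuous in time with values in $C^4$, so it is a classical solution of
  \eqref{eq:frame}. That system is strictly parabolic by \eqref{eq:shi}, and
  Schauder theory shows that $h_\ep$ is smooth.
\end{proof}

\section{Breathers and solitons}\label{sec:proof}

Let $g_\ep(t)=\bar g+h_\ep(t)$, and let $W_\ep(t)$ be its DeTurck field. By
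\eqref{eq:expansion}, for small $\ep$ these metrics are complete and have
uniformly bounded curvature, and $W_\ep=O(\ep)$ in $C^3$. We must show that the
motion of $g_\ep(t)$ is not merely an effect of the choice of coordinates. We
detect it in the lowest eigenvalue $\nu_\ep$ of $\Ric[g_\ep]$ with respect to
$g_\ep$.

\begin{lemma}\label{lem:eigenvalue}
  Let $\beta:=\frac12(Xu-\partial_tu)$, with $u$ as in \eqref{eq:v}, and let
  $\nu_*$ be the lowest eigenvalue of the tensor $\beta\eta$ on $T\Nf$. Then
  \[
    \nu_\ep=\ep\,\nu_*+O(\ep^2)\qquad\text{uniformly on }\Mf\times\R .
  \]
  Moreover $\nu_*\le0$, with equality precisely where $\beta\eta=0$.
\end{lemma}

\begin{proof}
  The last assertion holds because $\eta$ is trace-free. The tensor $v=u\eta$
  is trace-free and divergence-free on $\Mf$, because $\eta$ is so on $\Nf$ and
  $\nabla u$ is tangent to $\Sigma$. The first variation of the Ricci tensor in
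  the direction $v$ is therefore $-\frac12$ times the Lichnerowicz Laplacian of
  $v$, namely
  \[
    -\tfrac12(\Delta_\Sigma u+2u)\,\eta=-\tfrac12(\partial_tu-Xu)\,\eta=\beta\eta .
  \]
  Up to errors $O(\ep^2)$, the metric is thus
  $g_\Sigma\oplus(g_\Nf+\ep u\eta)$ and its Ricci tensor is
  $2\sigma g_\Sigma\oplus\ep\beta\eta$. Since $\nu_*\le0<2\sigma$, the lemma
  follows by comparing Rayleigh quotients.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}}]
  We treat $n=6$ first.

  \medskip\noindent\emph{Part} (i). Take $m=0$ and $P=2\pi/\omega$. The vector
  field $X+W_\ep(t)$ is bounded and $P$-periodic, so $-X-W_\ep(t)$ generates
  diffeomorphisms $\phi_t$, $t\in\R$, with $\phi_0=\mathrm{id}$ and
  $\phi_{t+P}=\phi_t\circ\phi_P$. By \eqref{eq:frame},
  \[
    g(t):=\phi_t^*g_\ep(t)
  \]
  is a complete Ricci flow of uniformly bounded curvature, and
  $g(t+P)=\phi_P^*g(t)$.

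  We claim that for small $\ep$,  \begin{equation}\label{eq:notiso}
    g_\ep(0)\text{ and }g_\ep(P/4)\text{ are not isometric.}
  \end{equation}
  Choose an orbit $\{r=r_*\}$ in $\Nf$ on which $\eta\ne0$. The function
  $|\Rm[g_\Nf]|^2$ is a positive multiple of $r^{-6}$, and we let $b_*$ be its
  value at $r_*$. Consider the curvature invariant
  \[
    \Theta:=R-\bigl(|\Rm|^2-R^2-b_*\bigr)^2,
  \]
  where $R$ is the scalar curvature and $|\Rm|^2=R_{ijkl}R^{ijkl}$. On a
  surface $|\Rm|^2=R^2$, so
  \[
    \Theta[\bar g]=4\sigma-\bigl(|\Rm[g_\Nf]|^2-b_*\bigr)^2 .
  \]
  This attains its maximum value $4$ exactly on the compact set
  $O=\{z=0,\ r=r_*\}$, and its upper limit at infinity is less than $4$. By
  \eqref{eq:expansion}, $\Theta[g_\ep(t)]$ also attains its maximum, and its
  maximum points converge to $O$ as $\ep\to0$, uniformly in $t$. Let $I_\ep(t)$
  be the minimum of $\nu_\ep(\cdot,t)$ over these points. It is an isometry
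  invariant of $g_\ep(t)$.

  At the tip we have $X=0$ and $u=\cos\omega t$, so
  $\beta=\frac\omega2\sin\omega t$ on $O$. The eigenvalues of $\eta$ are
  constant on $O$, and we call the lowest one $\lambda_*<0$. Lemma
  \ref{lem:eigenvalue} gives
  \[
    I_\ep(0)=o(\ep)\qquad\text{and}\qquad
    I_\ep(P/4)=\tfrac\omega2\lambda_*\,\ep+o(\ep),
  \]
  which proves \eqref{eq:notiso}.

  Suppose now that some $g(t_0)$ were a soliton, with
  $\Ric=\frac12\Lie_Yg+\mu g$. Then $\Lie_Yg$ is bounded, so the component of
  $Y$ along minimising geodesics from a fixed point grows at most linearly.
  Hence $Y$ is complete, and generates a self-similar Ricci flow of bounded
  curvature. By Theorem \ref{thm:cz}, this agrees with $g(t)$ for $t\ge t_0$ as
  long as it exists, and so
  \[
    \sup_\Mf|\Rm[g(t)]|=\frac{\sup_\Mf|\Rm[g(t_0)]|}{1-2\mu(t-t_0)} .
  \]
  The left-hand side is positive and periodic, which forces $\mu=0$. Then all
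  the metrics $g(t)$ are isometric, contradicting \eqref{eq:notiso}.

  \medskip\noindent\emph{Part} (ii). Take $m=1$. Differentiating \eqref{eq:sym}
  with respect to $\alpha$ gives
  $\partial_tg_\ep=\omega\Lie_{\partial_\theta}g_\ep$. From now on we work at
  $t=0$, where \eqref{eq:frame} becomes
  \[
    \Ric[g_\ep]=\tfrac12\Lie_{Y_\ep}g_\ep,\qquad
    Y_\ep:=X+W_\ep-\omega\partial_\theta .
  \]
  So $g_\ep$ is a steady soliton. Suppose that, along a sequence $\ep\to0$,
  there were functions $f_\ep$ with $\Ric[g_\ep]=\nabla^2f_\ep$, where gradient
  and Hessian now refer to $g_\ep$. Then $K_\ep:=\nabla f_\ep-Y_\ep$ is a
  Killing field of $g_\ep$. Since $X$ is a gradient with respect to $\bar g$,
  the dual one-forms satisfy
  \begin{equation}\label{eq:curl}
    \dd K_\ep^\flat=-\dd Y_\ep^\flat\longrightarrow
    \omega\,\dd(\partial_\theta^\flat)\qquad\text{locally uniformly.}
  \end{equation}

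  Recall that a Killing field $K$ has $\nabla K^\flat=\frac12\dd K^\flat$, and
  that $(K,\nabla K)$ solves a linear ODE along geodesics whose coefficients are
  given by the curvature. Hence any sequence of Killing fields of $g_\ep$ whose
  $1$-jets are bounded at one point subconverges in $C^1_{\rm loc}$ to a Killing
  field of $\bar g$. Note also that $\bar g$ has no nonzero parallel vector
  field, because its curvature tensor annihilates no nonzero vector.

  Fix $x_0\in\Mf$. If $|K_\ep(x_0)|\to\infty$ along a subsequence, then by
  \eqref{eq:curl} the fields $K_\ep/|K_\ep(x_0)|$ subconverge to a nonzero
  parallel field, which is impossible. So $K_\ep$ subconverges to a Killing
  field $K$ of $\bar g$. By \eqref{eq:curl}, $K-\omega\partial_\theta$ is
  parallel, and hence $K=\omega\partial_\theta$.

  The flow of $K_\ep$ preserves $\nu_\ep/\ep$. Letting $\ep\to0$ and using Lemma
  \ref{lem:eigenvalue}, we find that $\nu_*(\cdot,0)$ is invariant under the
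  rotations $\rho_\alpha$. However, with $U_1=a(s)\ee^{\ii\theta}$ we have
  \[
    \beta(\cdot,0)=\tfrac12\mathrm{Re}\Bigl(
    \bigl(2\tanh s\;a'(s)-\ii\omega a(s)\bigr)\ee^{\ii\theta}\Bigr),
  \]
  and the coefficient of $\ee^{\ii\theta}$ is $(2-\ii\omega)s+O(s^3)$. On a
  small circle around the tip, $\beta(\cdot,0)$ therefore vanishes at exactly
  two points. Over a point of $\Nf$ where $\eta\ne0$, the function
  $\nu_*(\cdot,0)$ is zero at these two points and negative on the rest of the
  circle. This contradiction shows that for all small $\ep$, the soliton $g_\ep$
  is not gradient.

  \medskip\noindent\emph{Higher dimensions.} For $n>6$ we take the product with
  Euclidean $\R^{n-6}$. In (i), this does not change $\Theta$, and it replaces
  $\nu_\ep$ by $\min\{\nu_\ep,0\}$, which has the same expansion. So the proof
  above applies unchanged. In (ii), a solution of $\Ric=\nabla^2f$ on the
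  product would restrict to a solution on the totally geodesic slice
  $\Mf\times\{0\}$, and there is none.
\end{proof}

\appendix

\section{Supporting results}

Consider a complete manifold of dimension at most six that has bounded
geometry, meaning that its injectivity radius is positive and all covariant
derivatives of its curvature are bounded. We write
$\|h\|_{H^k_\ul}:=\sup_y\|h\|_{H^k(B_1(y))}$. The Sobolev inequalities and
interior elliptic estimates hold on unit balls with uniform constants, and
$\|h\|_{H^k}^2$ is comparable to $\int\|h\|^2_{H^k(B_1(y))}\,\dd y$. It follows
that for $k\ge4$ we have $H^k\subset H^k_\ul\subset C^{k-4}$, that $H^k_\ul$ is
a Banach algebra, and that multiplication $H^k_\ul\times H^k\to H^k$ is bounded.

Let $A$ be the sum of $\Delta$ and a symmetric bundle endomorphism that is
bounded together with all its derivatives. Then $A$ is self-adjoint with domain
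$H^2$. For even $k$ and any $\Lambda>\sup\mathrm{spec}\,A$, elliptic regularity
gives the equivalence of norms
\begin{equation}\label{eq:normeq}
  \|h\|_{H^k}\simeq\|(\Lambda-A)^{k/2}h\|_{L^2}.
\end{equation}
In particular, a bounded operator on $L^2$ that commutes with $A$ is bounded on
$H^k$.

The next lemma is the standard way of inserting a slowly varying weight into an
estimate.

\begin{lemma}\label{lem:weight}
  Let $T=-\Delta+B$ act on $G$-invariant tensors on $\Nf$ or on $\Mf$, where $B$
  commutes with multiplication by functions of $r$. If $T:H^8\to H^6$ is an
  isomorphism with $\|T^{-1}\|\le C_0$, then
  \[
    \|r\,T^{-1}f\|_{H^8}\le C\|rf\|_{H^6},
  \]
  where $C$ depends only on $C_0$ and the manifold.
\end{lemma}

\begin{proof}
  For $N\ge1$ let $\chi=1+r/N$. Every derivative of $\log\chi$ of positive order
  is $O(1/N)$. Hence $\chi T\chi^{-1}-T=\Delta-\chi\Delta\chi^{-1}$ has norm
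  $O(1/N)$ as an operator from $H^8$ to $H^6$. For $N$ large depending on $C_0$,
  the operator $\chi T\chi^{-1}$ therefore has an inverse of norm at most
  $2C_0$. The tensor $\chi^{-1}(\chi T\chi^{-1})^{-1}(\chi f)$ lies in $H^8$ and
  is mapped to $f$ by $T$, so it equals $T^{-1}f$. Since $\chi$ is comparable to
  $r$, the estimate follows.
\end{proof}

The structure of \eqref{eq:LQ} comes from the following formula for the
Ricci--DeTurck operator.

\begin{lemma}{\rm\cite[Lemma 2.1]{Shi89}}
  Let $g$ and $\bar g$ be metrics, and let $W$ be the DeTurck field of $g$
  relative to $\bar g$. With $\nabla$ and $R_{ijkl}$ denoting the connection and
  curvature of $\bar g$,
  \begin{equation}\label{eq:shi}
  \begin{aligned}
    \bigl(-2\Ric[g]+\Lie_Wg\bigr)_{ij}
    ={}&g^{ab}\nabla_a\nabla_bg_{ij}
    -g^{ab}g_{ip}\bar g^{pq}R_{jaqb}-g^{ab}g_{jp}\bar g^{pq}R_{iaqb}\\
    &+\bigl(g^{-1}*g^{-1}*\nabla g*\nabla g\bigr)_{ij}.
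  \end{aligned}
  \end{equation}
\end{lemma}

We used the following uniqueness theorem to see that the breather is not a
soliton.

\begin{thm}{\rm\cite[Theorem 1.1]{CZ06}}\label{thm:cz}
  Two complete Ricci flows on a time interval $[0,T]$ that have uniformly
  bounded curvature and the same initial metric coincide.
\end{thm}

\end{document}
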